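\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
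\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\et}{\text{\'et}}

\title{Detecting Greek letter elements in iterated algebraic K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 19D55; Secondary 55P42, 55Q45}

\begin{document}

\begin{abstract}
Angelini-Knoll conjectured that algebraic K-theory takes a commutative ring spectrum detecting the $n$-th Greek letter family to one detecting the next family, and in particular that the $n$-fold iterated K-theory of the integers detects the $n$-th family. We prove the second statement at every height and every prime. More generally, if $R$ is a rationally nontrivial commutative ring spectrum or a field of characteristic different from $p$, then $\K^{(n)}(R)$ detects every $p$-primary stable homotopy class of Adams--Novikov filtration at most $n$. This includes the whole divided $n$-th Greek letter family. We also prove the first statement for $n=1$ at odd primes: the K-theory of any commutative ring spectrum of height at least one detects the whole divided $\beta$-family.
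\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
According to the Lichtenbaum--Quillen conjecture, now a theorem, the algebraic K-theory of a number ring is $v_1$-periodic in high degrees, where it is related to special values of zeta functions. For the Riemann zeta function, the denominators of these values are already visible in the stable homotopy groups of spheres, as orders of the image of the J-homomorphism. Quillen \cite{Qui76} showed that the unit map $\pi_*S\to\K_*(\bZ)$ is injective on the image of J in degrees $4i-1$. Thus the K-theory of a ring of height zero sees elements of height one in the sphere. This paper concerns the analogous statement at higher heights.

Fix a prime $p$ and let $N^n=BP_*/(p^\infty,v_1^\infty,\dots,v_{n-1}^\infty)$. The chromatic resolution of Miller--Ravenel--Wilson \cite{MRW77} gives a homomorphism
\[ \Ext^0_{BP_*BP}(BP_*,N^n)\longrightarrow \Ext^n_{BP_*BP}(BP_*,BP_*) \]
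to the $n$-line of the Adams--Novikov spectral sequence. Those classes in its image which survive nontrivially to $E_\infty$ represent the \emph{divided $n$-th Greek letter family} in $\pi_*S$. The \emph{$n$-th Greek letter family} consists of the elements coming from $v_n^i/pv_1\cdots v_{n-1}$ with $i\ge1$. For $n=1,2,3$ these are the elements $\alpha_i$, $\beta_i$ and $\gamma_i$, which exist and are nonzero for all $i$ when $p\ge 3$, $5$ and $7$ respectively. A ring spectrum \emph{detects} a class if its unit map sends that class to a nonzero element. Assuming that the two families in question exist, Angelini-Knoll proposed the following.

\begin{conj}[{\cite[Conjecture 1.1]{AK23}}]\label{conj}
Algebraic K-theory takes a commutative ring spectrum $R$ detecting the $n$-th Greek letter family to one detecting the $(n+1)$-st.
\end{conj}

He singled out the consequence that the $n$-fold iterate $\K^{(n)}(\bZ)$ should detect the $n$-th family for large $p$. His main theorem is that, for $p\ge5$ and $q$ a prime power generating $(\bZ/p^2)^\times$, the spectra $\K(\K(\bF_q)_p)$ and $\K(\K(\bZ))$ detect $\beta_i$ for $i\not\equiv0\bmod p$. He also asked whether the entire divided $\beta$-family is detected.

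Much has since been learned about the heights of these spectra. K-theory raises the height of a commutative ring spectrum by exactly one \cite{CMNN,LMMT,BSY}, and Yuan \cite{Yua26} proved that $\K^{(n)}(F)$ is $T(n)$-locally nontrivial for every field $F$ of characteristic different from $p$. See \cite{Vee18,Fan26,Zha26} for related results on iterated Hochschild homology. Such results concern the powers of $v_n$ in homotopy with coefficients. They do not say whether the iterated Bocksteins of these powers are nonzero. Low-degree classes related to $\alpha_1$, $\beta_1$ and $\gamma_1$ enter the computations of \cite{AR02,AKACHR}. Devalapurkar--Hahn--Lee--Yuan \cite{DHLY} study the image of the sphere in the motivic $E_2$-page for $\TC(BP)$, and report that a finite range of $\gamma$-classes have nonzero image there.

Write $\Fil^s$ for the Adams--Novikov filtration of the $p$-primary stable stems. We say that a ring spectrum $A$ \emph{detects filtration $\le s$} if, for every $d>0$, the $p$-primary part of the kernel of $\pi_dS\to\pi_dA$ lies in $\Fil^{s+1}$. Such a ring detects the divided $n$-th Greek letter family for each $n\le s$. Our main theorem is the following.

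\begin{thm}\label{main}
Let $p$ be any prime. Let $R$ be a commutative ring spectrum with $R\wedge H\bQ\ne0$, or a field of characteristic different from $p$. Then $\K^{(n)}(R)$ detects filtration $\le n$ for every $n\ge1$.
\end{thm}

\begin{cor}\label{integers}
For all $n$ and $p$, the spectrum $\K^{(n)}(\bZ)$ detects the divided $n$-th Greek letter family. In particular, $\K(\K(\bZ))$ detects every $\beta_i$ for $p\ge5$, and $\K(\K(\K(\bZ)))$ detects every $\gamma_i$ for $p\ge7$.
\end{cor}

Fewer iterations would not detect these families; see Remark \ref{sharp}. We deduce Theorem \ref{main} from a version which starts at any positive height.

\begin{thm}\label{height m}
Let $p$ be any prime and $m\ge1$. Let $R$ be a connective commutative $S_p$-algebra such that $\pi_0R=\bZ_p$ and $\pi_iR$ is torsion for $i>0$. Suppose that there is a ring map $R\to(L_mS)_p$, or that $m=1$ and $L_{K(1)}R\neq0$. Then $\K^{(n)}(R)$ detects filtration $\le m+n$ for every $n\ge0$.
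\end{thm}

For each $m$, an example is the connective ring with $\pi_0=\bZ_p$ and $\pi_i=\pi_iL_m(S_p)$ for $i>0$. For $m=1$ we may take $R=\K(\bF_q)_p$ with $q$ any prime power prime to $p$. Hence $\K(\K(\bF_q)_p)$ detects the entire divided $\beta$-family, which answers the question from \cite{AK23}. So whenever one of Behrens' congruences between modular forms \cite{Beh09} corresponds to a homotopy class, that class is nonzero in iterated K-theory. For a single application of K-theory at height one we can drop all the conditions on $\pi_*R$.

\begin{thm}\label{height one}
Let $p$ be odd and let $R$ be a commutative ring spectrum with $L_{K(1)}R\ne0$. Then $\K(R)$ detects filtration $\le2$. Consequently, Conjecture \ref{conj} holds for $n=1$. Conversely, if $p\ge5$ and $\K(R)$ detects infinitely many $\beta_i$, then $L_{K(1)}R\ne0$.
\end{thm}

We do not settle Conjecture \ref{conj} for arbitrary $R$ when $n\ge2$; see Remark \ref{open}.

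Our starting point is Yuan's method \cite{Yua26}. A $C_p$-Tate construction lowers height, and on connective spectra its homotopy fixed points for the residual circle action restore the height. The trace maps iterated K-theory to such fixed points. Yuan applies this to a single Lubin--Tate theory. That proves nonvanishing, but the target is complex orientable and so detects no torsion in $\pi_*S$. We instead glue Tate constructions and homotopy fixed points along a modification of the whole chromatic tower. The result is a ring $Y$ of low height with an action of the $n$-torus. We then show that a class which vanishes in its homotopy fixed points must pass through $m+n+1$ maps that are zero in $BP$-homology. No K-theory groups of higher height have to be computed.

\subsection{Conventions}
Commutative ring spectra and ring maps are $E_\infty$. Group actions are Borel, $\bT$ is the circle, and $\K$ is connective K-theory. We write $X_p$ for the $p$-completion of $X$, $L_j$ for $E(j)$-localization, and $\Gamma_jX$ for the fiber of $X\to L_jX$. The telescope of a finite complex of type $i$ is denoted $T(i)$. We call a map a \emph{chromatic equivalence} if it is a $T(i)$-equivalence for all $i\ge1$. Examples are $p$-adic equivalences and maps with bounded above cofiber.

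The letter $k$ denotes an algebraically closed field of characteristic $p$, with Witt vectors $W$ and $p$-complete spherical Witt vectors $S_W$. We have $\pi_*S_W=\pi_*S\otimes W$, and the unit $S_p\to S_W$ has a retraction as a map of spectra. For $j\ge1$, the $S_W$-algebra $E_j$ is the Lubin--Tate theory of the Honda formal group of height $j$ over $k$. In particular $E_1\simeq(KU\wedge S_W)_p$.

We use repeatedly that if $A\to B$ is a ring map and $B$ detects filtration $\le s$, then so does $A$.

\section{Overview of the toolkit}

\subsection{Chromatic localizations and the Adams--Novikov filtration}
We begin with three known results.

\begin{thm}[{\cite[Theorems 7.5.2, 7.5.6 and Chapter 8]{Rav92}}]\label{smash}
The localization $L_j$ is smashing. For $j\ge1$, the spectrum $L_jS$ lies in the thick subcategory generated by the $E_j$-modules. If $X$ is $p$-local and $BP_*X$ is flat over $BP_*$, then $BP_*\Gamma_{j-1}X\cong\Sigma^{-j}N^j\otimes_{BP_*}BP_*X$.
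\end{thm}

\begin{thm}[The chromatic Nullstellensatz \cite{BSY}]\label{null}
Let $R$ be a commutative ring spectrum. If $L_{K(1)}R\ne0$, there is a ring map $R\to E_1$ for some $k$. If $R\wedge H\bQ\ne0$, there is a ring map $R\to F[u^{\pm1}]$, where $F$ is a field of characteristic zero and $|u|=2$.
\end{thm}

\begin{thm}[{Goerss--Hopkins--Miller, Lurie \cite[Theorem 5.0.2]{Lur18}}]\label{GHM}
Let $B$ be a $K(1)$-local commutative $E_j$-algebra whose formal group becomes isomorphic to $\widehat{\mathbb G}_m$ over $\pi_0(B)/p$. Then there is a map of commutative $S_W$-algebras $E_1\to B$.
\end{thm}

Let $\overline{BP}$ be the fiber of $S_{(p)}\to BP$. For a $p$-local spectrum $X$, the subgroup $\Fil^s\pi_*X$ is the image of $\pi_*(\overline{BP}^{\wedge s}\wedge X)$. Since $S_p$ is a retract of $S_W$, a class of positive degree in $\pi_*S_{(p)}$ has the same filtration as its image in $\pi_*S_W$. The next lemma is standard.

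\begin{lem}\label{raise}
If $f\colon X\to X'$ is zero on $BP_*$, then $f_*\Fil^s\subseteq\Fil^{s+1}$.
\end{lem}
\begin{proof}
Since $BP_*\overline{BP}$ is flat, $\overline{BP}^{\wedge s}\wedge f$ is zero on $BP_*$. Every homotopy class in its image therefore has zero Hurewicz image, and lifts to $\overline{BP}^{\wedge (s+1)}\wedge X'$.
\end{proof}

\subsection{Purity and the iterated trace}
The purity theorem \cite{LMMT,CMNN} says that, for $i\ge1$, K-theory sends $T(i-1)\vee T(i)$-equivalences of ring spectra to $T(i)$-equivalences. Here $T(0)=S[1/p]$. We need a form of it that can be iterated.

\begin{lem}\label{purity}
Let $f\colon R\to R'$ be a map of connective commutative ring spectra which is bijective on $\pi_0$. If $f$ is a chromatic equivalence, then so is $\K^{(n)}(f)$. If $f$ is a rational equivalence, then so is $\K^{(n)}(f)$.
\end{lem}
\begin{proof}
The map $\K(f)$ is again bijective on $\pi_0$, so we may take $n=1$. The rational statement is due to Waldhausen \cite{Wal78}. Suppose $f$ is a chromatic equivalence. Purity shows that $\K(f)$ is a $T(i)$-equivalence for $i\ge2$.

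For $i=1$, let $L$ be the smashing localization at $T(0)\vee T(1)$. By purity we may replace $R$ by $LR$. There is a $T(1)$-local fiber sequence
\[ \K(LR\wedge\End(S/p))\longrightarrow\K(LR)\longrightarrow\K(R[1/p]). \]
The map $f$ induces an equivalence on the ring in the first term. The fiber of $BGL(R[1/p])\to BGL(\pi_0R[1/p])$ is simply connected, with uniquely $p$-divisible homotopy groups. Hence
\begin{equation}\label{trunc}
\K(R[1/p])\longrightarrow\K(\pi_0R[1/p])\quad\text{is a $p$-adic equivalence,}
\end{equation}
and $f$ induces a $T(1)$-equivalence on the third term as well.
\end{proof}

Let $Y$ be a commutative ring spectrum with an action of $\bT$. By the universal property of $\THH$, the identity of $Y$ extends to an equivariant ring map $\THH(Y)\to Y$. Together with the multiplicative trace \cite{BGT14} this gives a ring map
$\K(Y)\to\THH(Y)^{h\bT}\to Y^{h\bT}$,
whose source does not depend on the action. If $\bT^n$ acts on $Y$, we obtain inductively a ring map
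\begin{equation}\label{theta}
\theta\colon\K^{(n)}(Y)\longrightarrow\K(Y^{h\bT^{n-1}})\longrightarrow Y^{h\bT^n}.
\end{equation}
It is natural for equivariant ring maps. This use of the trace is taken from \cite{Yua26}.

\subsection{Iterated Tate constructions}
Fix $n\ge0$. Let $\bT_a$ be the $a$-th factor of $\bT^n$, and let $V=C_p^n\subset\bT^n$. For a spectrum $M$ with $\bT^n$-action, write
\[ o_aM\longrightarrow h_aM\xrightarrow{\ \can_a\ }t_aM \]
for the cofiber sequence of homotopy orbits, homotopy fixed points and Tate construction for $C_p\subset\bT_a$. Each term has a $\bT^n$-action through the isomorphism $\bT_a/C_p\cong\bT_a$. The transformation $\can_a$ is lax symmetric monoidal \cite[\S I.3]{NS18}. For $J\subseteq\{1,\dots,n\}$ put
\[ \Theta_J=\epsilon_n\circ\dots\circ\epsilon_1,\qquad\epsilon_a=\begin{cases}t_a&a\in J,\\ h_a&a\notin J.\end{cases} \]
The underlying spectrum of $\Theta_J(M)$ is defined for any spectrum $M$ with $V$-action, and receives a natural map from $M^{hV}=\Theta_\emptyset(M)$. Let $\rho_J$ be the sum of the nontrivial complex characters of $V$ which factor through the projection to $C_p^J$.

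Let $G$ be the $p$-divisible group of $E_j$. For a finite abelian $p$-group $H$ with character group $H^*$, the ring $E_j^0(BH)$ is finite free over $\pi_0E_j$ and represents $\Hom(H^*,G)$. The Euler class of a character is the coordinate of its image in $G$ \cite{HKR}. The following is a variant of the blueshift results of \cite{BHNNNS} and \cite[\S5]{Yua26}.

\begin{lem}\label{blue}
\leavevmode
\begin{enumerate}
\item The Euler class of $\rho_J$ is a unit in $\pi_*\Theta_J(\tau_{\ge0}E_j)$, where $E_j$ has the trivial action.
\item Let $B$ be an $L_j$-local commutative ring spectrum with $\bT^n$-action. Then $\Theta_J(\tau_{\ge0}B)$ is $T(i)$-acyclic for $i>\max(0,j-|J|)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\chi$ be a summand of $\rho_J$ and let $H$ be its kernel. Let $a$ be the first index such that the $a$-th factor of $V$ acts nontrivially, hence freely, on $V/H$. Then $a\in J$, and for every $M$ the spectrum
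\[ \epsilon_{a-1}\cdots\epsilon_1(M\wedge V/H_+)\simeq\epsilon_{a-1}\cdots\epsilon_1(M)\wedge V/H_+ \]
is annihilated by $t_a$. The cofiber of $S^0\to S^\chi$ is built from two cells of type $V/H$. Therefore $\Theta_J(M)\to\Theta_J(M\wedge S^{\rho_J})$ is an equivalence. By the Thom isomorphism this proves (1). It also shows that $M^{hV}\to\Theta_J(M)$ factors through
\[ \Phi(M)=\colim_r\,(M\wedge S^{r\rho_J})^{hV}. \]

For (2), the ring in question is an algebra over $\Theta_J(\tau_{\ge0}L_jS)$, so we may take $B=L_jS$ with trivial action. The case $j=0$ is clear. A ring whose unit factors through a $T(i)$-acyclic spectrum is $T(i)$-acyclic, so it suffices to treat $\Phi(\tau_{\ge0}L_jS)$. The functor $\Phi$ is exact. It sends a bounded above spectrum to a filtered colimit of bounded above spectra, which is $T(i)$-acyclic. By Theorem \ref{smash}, we are reduced to $\Phi(M)$ for an $E_j$-module $M$. This is a module over $\Phi(E_j)=E_j^{BV}[e^{-1}]$, where $e$ is the Euler class of $\rho_J$.

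It is now enough to show that $I_i=(p,v_1,\dots,v_{i-1})$ generates the unit ideal of $\pi_*\Phi(E_j)$. Otherwise $\pi_0\Phi(E_j)$ has a map to a field $\kappa$ over which $I_i$ vanishes. The group scheme $G[p]_\kappa$ has order $p^j$. Its identity component has order at least $p^i$. It has at least $p^{|J|}$ points, because $e$ is invertible. Thus $j\ge i+|J|$, a contradiction.
\end{proof}

\section{Detecting Greek letter elements in iterated algebraic K-theory}
Fix $m\ge1$ and $n\ge0$. A \emph{tower} is a diagram $\cdots\to X_{j+1}\to X_j\to\cdots$ indexed by $\bZ$. We regard a single spectrum as a constant tower.

\subsection{A modified chromatic tower}
Give $E_j$ the trivial $\bT^n$-action and write $h=\Theta_\emptyset$. The unit $E_j\to hE_j$ is an equivariant ring map. Applying $h^r$ to it gives maps $h^rE_j\to h^{r+1}E_j$, and we set
\[ \cE_j=\colim_r h^rE_j. \]
This is a commutative $E_j$-algebra with $\bT^n$-action. Its underlying ring is the colimit of the rings $E_j^{BC_{p^r}^n}$ along the maps induced by the surjections $C_{p^{r+1}}\to C_{p^r}$. So $\pi_*\cE_j$ is even and flat over $\pi_*E_j$, and $E_j$ is a nonequivariant retract of $\cE_j$.

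\begin{defin}
Put $P_j=0$ for $j<0$, $P_0=L_0S_W$, and
\[ P_j=L_{j-1}S_W\times_{L_{j-1}\cE_j}\cE_j\qquad\text{for }j\ge1. \]
Since $\cE_j$ is $L_j$-local, there are maps $P_{j+1}\to L_jS_W\to P_j$. They make $P$ a tower of commutative $S_W$-algebras with $\bT^n$-action, where $S_W$ has the trivial action. Define the tower $X$ in the same way, but with
\[ X_j=\tau_{\ge0}L_{j-1}S_W\times_{\tau_{\ge0}L_{j-1}\cE_j}\tau_{\ge0}\cE_j\qquad\text{for }j\ge1. \]
Each $X_j$ is bounded below, and there are maps of towers $S_W\to X\to P$. We write $I=\fib(S_W\to X)$ and $Q=\fib(S_W\to P)$.
\end{defin}

\begin{defin}
A tower $Z$ is \emph{alternating from $b$} if $Z_{j+1}\to Z_j$ is an equivalence for $j<b$, and $BP_*Z_j$ is concentrated in degrees congruent to $j-b$ modulo $2$ for $j\ge b$.
\end{defin}

In such a tower the maps $Z_{j+1}\to Z_j$ with $j\ge b$ are zero on $BP_*$, for reasons of parity.

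\begin{lem}\label{alternating}
The tower $Q$ is alternating from $-1$.
\end{lem}
\begin{proof}
We have $Q_j=S_W$ for $j<0$ and $Q_0=\Gamma_0S_W$, which have the required parities. For $j\ge1$,
\[ Q_j\simeq\fib(\Gamma_{j-1}S_W\to\Gamma_{j-1}\cE_j). \]
The module $BP_*\cE_j$ is even, and it is flat over $BP_*$ by Landweber exactness. By Theorem \ref{smash}, it suffices to prove that $N^j\otimes W\to N^j\otimes_{BP_*}BP_*\cE_j$ is injective. For this we may replace $\cE_j$ by its retract $E_j$.

Every nonzero $BP_*$-submodule of $N^j\otimes W$ meets $BP_*/I_j\otimes k$, the submodule annihilated by $I_j$. By flatness it is therefore enough to see that
\[ BP_*/I_j\otimes k\longrightarrow (BP_*E_j)/I_j\cong k[u^{\pm1}][t_1,t_2,\dots] \]
is injective. This is the base change to $k$ of a map of comodule algebras defined over $\bF_p$. The kernel of that map is an invariant ideal of $BP_*/I_j$. A nonzero invariant ideal contains a nonzero primitive, hence a power of $v_j$. Since $v_j$ is a unit in the target, the kernel is zero.
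\end{proof}

\subsection{Lowering the height}
Let $q\colon F\to F'$ be a natural transformation and $Z$ a tower. Define a new tower by
\[ (q\star Z)_j=F(Z_j)\times_{F'(Z_j)}F'(Z_{j+1}). \]
This is functorial in $q$ and $Z$, and $q\star Z\simeq F(Z)$ if $Z$ is constant. If $F$ and $F'$ are exact, then $q\star Z$ is exact in $Z$. In that case $(q\star Z)_j$ is the fiber of $F(Z_j)\to F'(Z_j/Z_{j+1})$, so there is a cofiber sequence
\begin{equation}\label{star}
F(Z_{j+1})\longrightarrow(q\star Z)_j\longrightarrow\fib(q)(Z_j/Z_{j+1}).
\end{equation}

\begin{defin}
For a tower $Z$ of spectra with $\bT^n$-action, let
\[ \cY(Z)=\can_n\star(\cdots\star(\can_1\star Z)). \]
Put $A=\cY(S_W)_m=S_W^{hV}$, $Y=\cY(X)_m$ and $\widehat Y=(L_mY)_p$.
\end{defin}

The map $A\to Y$ is a $\bT^n$-equivariant map of commutative $S_W$-algebras, with fiber $\cY(I)_m$. Unwinding the definition, $Y$ is the limit of a diagram of shape $(\bullet\to\bullet\leftarrow\bullet)^n$ with entries
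\begin{equation}\label{entries}
\Theta_J(X_{m+|J'|}),\qquad J'\subseteq J\subseteq\{1,\dots,n\}.
\end{equation}
The $2^n$ corners of this diagram are the entries with $J'=J$.

\begin{prop}\label{height Y}
The map $Y\to\widehat Y$ is a chromatic equivalence.
\end{prop}
\begin{proof}
It suffices to treat $Y\to L_mY$. For $i>m$, Lemma \ref{blue} shows that all the entries \eqref{entries} are $T(i)$-acyclic. So $Y$ and $L_mY$ are both $T(i)$-acyclic.

Let $1\le i\le m$. The ring $Y$ is an algebra over $\tau_{\ge0}L_{m+n}S$, and the map $\tau_{\ge0}L_{m+n}S\to L_{m+n}S$ is a $T(i)$-equivalence. Hence $T(i)\wedge Y$ is $L_{m+n}$-local. It is $K(l)$-acyclic for $l>i$, so it is $L_m$-local. Since $L_m$ is smashing, $T(i)\wedge Y\to T(i)\wedge L_mY$ is an equivalence.
\end{proof}

The rings $\cE_j$ were built into the tower for the sake of Proposition \ref{KU} below. Its proof needs the following classical fact about determinants (compare \cite{Gro79}). Yuan \cite[\S5]{Yua26} uses determinants for a similar purpose, one height lower.

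\begin{lem}\label{det}
Let $j\ge2$ and $O=\pi_0(E_j)/p=k[[u_1,\dots,u_{j-1}]]$. Over $O[u_1^{-1}]$, let $G^\circ$ and $G^{\et}$ be the connected part and the \'etale quotient of $G$. Then the rank one $\bZ_p$-local systems $\Hom(G^\circ,\mu_{p^\infty})$ and $\det T_pG^{\et}$ are isomorphic.
\end{lem}
\begin{proof}
Let $O'$ be the perfection of $O$. As $O[u_1^{-1}]$ is a normal domain, it suffices to compare the two monodromy characters over the fraction field of $O'$. The contravariant Dieudonn\'e module $\mathbb D(G)$ over $O'$ is free of rank $j$ over $W(O')$. Since $G$ has dimension one, Frobenius acts on a generator of $\det\mathbb D(G)$ by $p$ times a unit. Since $O'$ is strictly henselian, the generator can be rescaled so that this unit is $1$. Over the fraction field we therefore have
$\mathbb D(G^\circ)\otimes\det\mathbb D(G^{\et})\cong\mathbb D(\mu_{p^\infty})$,
which is the claim.
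\end{proof}

\begin{prop}\label{KU}
If $m=1$, there is a map of commutative $S_W$-algebras $E_1\to\widehat Y$.
\end{prop}
\begin{proof}
Here $\widehat Y=L_{K(1)}Y$. By Lemma \ref{blue}, the entries \eqref{entries} with $J'\ne J$ are $K(1)$-acyclic. When $j=|J|+1$, so are $\Theta_J(\tau_{\ge0}L_{j-1}S_W)$ and $\Theta_J(\tau_{\ge0}L_{j-1}\cE_j)$. Hence
\[ \widehat Y\simeq\prod_J B_J,\qquad B_J=L_{K(1)}\Theta_J(\tau_{\ge0}\cE_{j}),\quad j=|J|+1. \]
The map $(\tau_{\ge0}\cE_j)^{hV}\to\cE_j^{hV}$ has bounded above cofiber. So $B_J$ is an algebra over $\cE_j^{hV}$, and in particular over $E_j$. This deals with $J=\emptyset$, and we now assume $j\ge2$.

The ring $\cE_j^{hV}$ receives compatible maps from the rings $E_j^{BC_{p^r}^n}$. Over $\pi_0B_J$ these classify a homomorphism $(\bQ_p/\bZ_p)^n\to G$. Since $B_J$ is an $L_{K(1)}E_j$-algebra, $\pi_0(B_J)/p$ is an $O[u_1^{-1}]$-algebra. Over this ring consider the composite
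\[ (\bQ_p/\bZ_p)^J\longrightarrow G\longrightarrow G^{\et}. \]
By Lemma \ref{blue}(1), it is injective on $p$-torsion in every geometric fiber. Its source and target are \'etale of height $j-1$, so it is an isomorphism. Lemma \ref{det} now gives $G^\circ\cong\mu_{p^\infty}$ over $\pi_0(B_J)/p$. That is, the formal group of $B_J$ is isomorphic to $\widehat{\mathbb G}_m$ modulo $p$. Theorem \ref{GHM} provides a map $E_1\to B_J$.
\end{proof}

\subsection{Detecting Greek letter elements in homotopy fixed points}
Forgetting both homotopy fixed point structures gives a ring map
\[ \varepsilon\colon A^{h\bT^n}=(S_W^{hV})^{h\bT^n}\longrightarrow S_W. \]
We now estimate its restriction to the fiber of $A^{h\bT^n}\to Y^{h\bT^n}$.

\begin{thm}\label{estimate}
There is a map of $p$-local spectra $Z\to S_W$ with the following properties.
\begin{enumerate}
\item The composite $\cY(I)_m^{h\bT^n}\to A^{h\bT^n}\xrightarrow{\varepsilon}S_W$ factors through $Z_p\to S_W$.
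\item The image of $\pi_*Z$ lies in $\Fil^{m+n+1}\pi_*S_W$.
\item The cofiber of $Z\to S_W$ is $L_{m+n}$-local.
\end{enumerate}
\end{thm}
\begin{proof}
We proceed in three steps.

\emph{Step 1: replacing $\can_a$ by a map of colimit-preserving functors.}
For a spectrum $M$ with $\bT^n$-action, let $d_aM=F((\bT_a)_+,M)$ be obtained by forgetting the action of $\bT_a$ and then coinducing. The forgetful map $h_aM\to M$ is equivariant for the other circles, so it is adjoint to a $\bT^n$-map $h_aM\to d_aM$. Let $d'_aM$ be the cofiber of the composite $o_aM\to h_aM\to d_aM$, and let $\delta_a\colon d_a\to d'_a$ be the quotient map. By construction there is a map of arrows from $\can_a$ to $\delta_a$. For every tower $M$ it induces a natural map
\[ \cY(M)\longrightarrow\cD(M):=\delta_n\star(\cdots\star(\delta_1\star M)). \]
For $M=S_W$ the target is coinduced from the trivial group, and the induced map on $\bT^n$-homotopy fixed points is $\varepsilon$.

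The functors $d_a$, $d'_a$ and $(-)_{h\bT_a}$ preserve colimits and bounded below objects, and they involve only the $a$-th circle. In particular, such functors for different indices commute with each other.

\emph{Step 2: passing to homotopy orbits.}
The norm map $\Sigma(-)_{h\bT_a}\to(-)^{h\bT_a}$ is an equivalence on $d_aM$, where both sides are $M$. If $M$ is bounded below, then $(o_aM)^{t\bT_a}$ vanishes after $p$-completion, by the Tate orbit lemma \cite[Lemmas I.2.1 and II.4.2]{NS18}. So the norm map is a $p$-adic equivalence on $d'_aM$ too. Homotopy fixed points preserve $p$-adic equivalences. Treating one circle at a time and using the commutation from Step 1, we find that the iterated norm map
\[ \cZ(M):=\Sigma^n\cD(M)_{h\bT^n}\longrightarrow\cD(M)^{h\bT^n} \]
is a $p$-adic equivalence for every tower $M$ of bounded below spectra. For $M=S_W$ it identifies $\cZ(S_W)$ with $S_W$.

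Put $Z=\cZ(Q)_m$. The terms of $I$ are bounded below, so in the diagram of spectra over $S_W$
\[ \cY(I)_m^{h\bT^n}\longrightarrow\cD(I)_m^{h\bT^n}\longleftarrow\cZ(I)_m\longrightarrow\cZ(Q)_m=Z \]
the middle map is a $p$-adic equivalence. This proves (1). The cofiber of $Z\to S_W$ is $\cZ(P)_m$, which is built by colimits and shifts from $P_m,\dots,P_{m+n}$. Since $L_{m+n}$ is smashing, this proves (3).

\emph{Step 3: parity.}
Let $\zeta_a=\Sigma(\delta_a)_{h\bT_a}$. By the commutation from Step 1,
\[ \cZ(M)\simeq\zeta_n\star(\cdots\star(\zeta_1\star M)). \]
The source of $\zeta_a$ is the functor which forgets the action of $\bT_a$. Its fiber is $\Sigma(o_a-)_{h\bT_a}\simeq\Sigma(-)_{h\bT_a}$. So \eqref{star} becomes a cofiber sequence
\begin{equation}\label{parity}
M_{j+1}\longrightarrow(\zeta_a\star M)_j\longrightarrow\Sigma(M_j/M_{j+1})_{h\bT_a}.
\end{equation}

Suppose $M$ is alternating from $b$. For $j<b$ the last term of \eqref{parity} vanishes, and $(\zeta_a\star M)_j\simeq M_b$. For $j\ge b$, the groups $BP_*(M_j/M_{j+1})$ have parity $j-b$. The space $B\bT$ has only even cells, so the homotopy orbits have $BP$-homology of the same parity. Thus both outer terms of \eqref{parity} have $BP$-homology of parity $j-b+1$, and so does the middle term. We conclude that $\zeta_a\star M$ is alternating from $b-1$.

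By Lemma \ref{alternating} and induction, $\cZ(Q)$ is alternating from $-n-1$, and $\cZ(Q)_{-n-1}\to S_W$ is an equivalence. Therefore $Z\to S_W$ is a composite of $m+n+1$ maps which are zero on $BP_*$. Lemma \ref{raise} gives (2).
\end{proof}

\subsection{Detecting Greek letter elements in algebraic K-theory}
For a commutative $S_W$-algebra $R$, write
\[ U(R)=\fib\bigl(\K^{(n)}(S_W)\to\K^{(n)}(R)\bigr). \]
All three theorems of the introduction rest on the next result.

\begin{thm}\label{technical}
Let $R$ be a connective commutative $S_W$-algebra with $\pi_0R=W$. Suppose that $R$ has an $S_W$-algebra map to $(L_mS_W)_p$, or that $m=1$ and $R$ has an $S_W$-algebra map to $E_1$. Let $x\in\pi_dS$ be a $p$-primary class with $d>0$. If the image of $x$ in $\pi_d(\K^{(n)}(S_W)_p)$ lifts to a torsion element of $\pi_d(U(R)_p)$, then $x\in\Fil^{m+n+1}$.
\end{thm}
\begin{proof}
For a commutative $S_W$-algebra $B$, let $cB=\tau_{\ge0}B\times_{H\pi_0B}HW$. This is connective with $\pi_0=W$, and $cB\to B$ is a chromatic equivalence. Under either hypothesis there is an $S_W$-algebra map $R\to\widehat Y$; in the second case we use Proposition \ref{KU}. Since $cR\simeq R$, we obtain maps
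\[ R\longrightarrow c\widehat Y\longleftarrow cY. \]
The second is a chromatic equivalence by Proposition \ref{height Y}. By Lemma \ref{purity}, so is $U(cY)\to U(c\widehat Y)$.

The arrow $S_W\to cY$ maps to the arrow $A\to Y$, and the latter is equivariant. Applying $\K^{(n)}$ and then the trace \eqref{theta} gives a map on fibers $U(cY)\to\cY(I)_m^{h\bT^n}$. Altogether we have a diagram
\begin{equation}\label{zigzag}
U(R)\longrightarrow U(c\widehat Y)\longleftarrow U(cY)\longrightarrow\cY(I)_m^{h\bT^n}\longrightarrow Z_p
\end{equation}
of spectra over $S_W$, with $Z$ as in Theorem \ref{estimate}. The first three terms map to $S_W$ through the ring map
\[ \K^{(n)}(S_W)\longrightarrow\K^{(n)}(A)\xrightarrow{\ \theta\ }A^{h\bT^n}\xrightarrow{\ \varepsilon\ }S_W. \]
This ring map extends to the $p$-completion of its source, and it sends $x$ to $x$.

Consider the functor $\Lambda M=L_{m+n}M\wedge\Sigma^{-1}S/p^\infty$, with its natural map $\Lambda M\to L_{m+n}M$. It inverts chromatic equivalences. So \eqref{zigzag} shows that $\Lambda(U(R)_p)\to\Lambda S_W$ factors through $\Lambda Z$.

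A torsion class in $\pi_d(U(R)_p)$ lifts to $\pi_d(U(R)_p\wedge\Sigma^{-1}S/p^\infty)$. The given lift of $x$ therefore produces a class in $\pi_d\Lambda(U(R)_p)$ whose image in $\pi_dL_{m+n}S_W$ is $x$. It follows that $x$ lies in the image of $\pi_dL_{m+n}Z$. By Theorem \ref{estimate}(3), $x$ vanishes in the cofiber of $Z\to S_W$. By Theorem \ref{estimate}(2), $x\in\Fil^{m+n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{height m}]
Put $R_W=R\wedge_{S_p}S_W$. In the second case of the theorem, use Theorem \ref{null} to choose $k$ so that $R$ maps to $E_1$. In either case $R_W$ satisfies the hypotheses of Theorem \ref{technical}. The map $S_W\to R_W$ is a rational equivalence, so $\pi_*U(R_W)$ is torsion by Lemma \ref{purity}. A class $x$ which vanishes in $\K^{(n)}(R)$ lifts to $\pi_*U(R_W)$. Theorem \ref{technical} gives $x\in\Fil^{m+n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
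By Theorem \ref{null} we may assume that $R$ is a field $F$ of characteristic different from $p$, or is $F[u^{\pm1}]$ with $F$ of characteristic zero. As $\K^{(n)}$ preserves filtered colimits, we may assume that $F$ is finitely generated. In both cases $\K_0(R)=\bZ$. We will construct a ring map from $\K(R)$ to a ring $R'$ to which Theorem \ref{height m} applies with $m=1$. Then $\K^{(n)}(R)$ maps to $\K^{(n-1)}(R')$, which detects filtration $\le n$.

Choose an automorphism $\sigma$ of an algebraic closure $\overline F$ over $F$ which acts with infinite order on $\mu_{p^\infty}$. Let $\overline R=R\otimes_F\overline F$ and
\[ B=(L_{K(1)}\K(\overline R))^{h\bZ}, \]
where $\bZ$ acts through $\sigma$. There is a ring map $\K(R)\to B$.

By Suslin \cite{Sus83,Sus84}, $L_{K(1)}\K(\overline F)$ is even with $\pi_{2i}=\bZ_p(i)$. So the rational homotopy of its homotopy fixed points is $\bQ_p$ in degrees $0$ and $-1$, and zero elsewhere. In the periodic case there is a $\sigma$-equivariant localization sequence \cite{BM08,BL14}
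\[ \K(\overline F)\longrightarrow\K(\overline F[u])\longrightarrow\K(\overline F[u^{\pm1}]). \]
By \eqref{trunc} its middle term is $p$-adically $\K(\overline F)$. Under this identification the first map is multiplication by the Euler characteristic of $\overline F\wedge_{\overline F[u]}\overline F\simeq\overline F\vee\Sigma^3\overline F$, which is zero. In both cases we conclude that $B\ne0$, that $\pi_iB[1/p]=0$ for $i\ge2$, and that $\pi_1B[1/p]$ has dimension at most one over $\bQ_p$.

By Theorem \ref{null} there is a ring map $B\to E_1$. The map $\K(R)\to B$ factors through $B'=\tau_{\ge0}B\times_{H\pi_0B}H\bZ_p$. The commutative $H\bQ_p$-algebra $B'[1/p]$ is free on at most one generator, of degree one. Since $E_1[1/p]$ is even, the map $B'[1/p]\to E_1[1/p]$ factors through $H\bQ_p$. So $B'$ maps to
\[ R'=\tau_{\ge0}\bigl(E_1\times_{E_1[1/p]}H\bQ_p\bigr). \]
This $S_p$-algebra has $\pi_0R'=\bZ_p$ and torsion higher homotopy groups. It maps to $E_1$, so $L_{K(1)}R'\ne0$, as required.
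\end{proof}

\begin{proof}[Proof of Corollary \ref{integers}]
The first statement is Theorem \ref{main} for $R=\bZ$. The classes $\beta_i$ and $\gamma_i$ are nonzero on the Adams--Novikov $2$-line and $3$-line by \cite{MRW77}. At the stated primes they are not boundaries, by sparseness. So they have filtration exactly $2$ and $3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{height one}]
For the first assertion we may take $R=E_1$, by Theorem \ref{null}. Let $x\in\pi_dS$ be $p$-primary with $d>0$, and suppose that $x$ vanishes in $\K(E_1)$. By Theorem \ref{main}, $x\in\Fil^2$. If $d\not\equiv-2\bmod 2p-2$, then $x\in\Fil^3$ by sparseness. So assume $d\equiv-2\bmod2p-2$.

Let $\ell$ be the connective Adams summand and $\ell_W=(\ell\wedge S_W)_p$. The $\ell_W[v_1^{-1}]$-module $E_1$ is free on $p-1$ generators of even degree. Extension followed by restriction of scalars is therefore multiplication by $p-1$ on K-theory, and $x$ vanishes in $\K(\ell_W[v_1^{-1}])$. There is a localization sequence \cite{BM08,BL14}
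\[ \K(W)\longrightarrow\K(\ell_W)\longrightarrow\K(\ell_W[v_1^{-1}]). \]
The field $W[1/p]$ has cohomological dimension one and surjective cyclotomic character, and $\K(k)_p\simeq H\bZ_p$. By \cite[Theorem A]{HM03}, it follows that
\[ \pi_{2i}(\K(W)_p)\cong H^0(W[1/p],\bZ_p(i))=0\qquad\text{for }i>0. \]
Hence $x$ vanishes in $\K(\ell_W)_p$, and so it lifts to $\pi_d(U(\ell_W)_p)$. Here we take $m=n=1$.

We claim that this group is torsion. By \cite{DGM}, $U(\ell_W)_p$ is the fiber of $\TC(S_W)_p\to\TC(\ell_W)_p$. For a map of connective ring spectra which is bijective on $\pi_0$, the relative terms of $\TC(-)_p$ and $(\Sigma\THH(-)_{h\bT})_p$ agree after inverting $p$ \cite[Corollary 2.9 and Theorem C]{AMMN}. Now $\THH(S_W)_p\simeq S_W$, and $\THH(\ell)$ is of finite type. So
\[ \pi_*(U(\ell_W)_p)[1/p]\cong W[1/p]\otimes\pi_*(\THH(\ell)/S_{(p)})_{h\bT}\cong W[1/p]\otimes_{\bQ}\widetilde{\mathrm{HC}}_*(\bQ[v_1]). \]
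The reduced cyclic homology of $\bQ[v_1]$ is $v_1\bQ[v_1]$, which lies in degrees divisible by $2p-2$. Since $p$ is odd, $d$ is not such a degree. This proves the claim, and Theorem \ref{technical} gives $x\in\Fil^3$.

Finally, suppose that $R$ is a commutative ring spectrum with $L_{K(1)}R=0$. Then $v_1^i$ vanishes in $\pi_*(R/p)$ for large $i$, and so $\alpha_i$ vanishes in $\pi_*R$. Thus a ring detecting the $\alpha$-family has $L_{K(1)}R\ne0$, and Conjecture \ref{conj} follows for $n=1$. Moreover $L_{K(1)}R=0$ implies $L_{T(2)}\K(R)=0$ \cite[Theorem A]{CMNN}. For $p\ge5$ this means that $v_2^i$ vanishes in $V(1)_*\K(R)$ for large $i$, and then $\beta_i$ vanishes in $\K_*(R)$. This proves the converse.
\end{proof}

\begin{rem}\label{sharp}
By \cite[Theorem A]{CMNN}, the spectrum $\K^{(n-1)}(\bZ)$ is $T(n)$-acyclic. As in the last paragraph of the preceding proof, it detects only finitely many members of any family obtained by iterating a $v_n$-self map. So $n$ iterations are needed to detect such a family. In particular, the numbers of iterations given for the $\beta$- and $\gamma$-families in Corollary \ref{integers} are the smallest possible.
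\end{rem}

\begin{rem}\label{open}
Theorems \ref{main} and \ref{height one} show that for $n=0$, and for $n=1$ at odd primes, the hypothesis of Conjecture \ref{conj} can be weakened to the assumption that $R$ has height at least $n$. This should not be expected for $n=2$. It is reported in \cite{DHLY} that the first class on the $3$-line with nonzero image in the motivic $E_2$-page for $\TC(BP)$ is $\alpha_1\beta_{p/p}$, and $\gamma_1$ lies in a lower degree. A proof of Conjecture \ref{conj} for arbitrary $R$ and $n\ge2$ would therefore probably have to use the detection hypothesis itself. We leave this case open.
\end{rem}

\end{document}
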